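# A symplectomorphism without periodic points on a Calabi–Yau threefold

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that Schoen's simply connected Calabi–Yau threefold, with a very general Kähler class, has a symplectomorphism without periodic points. It follows that such maps exist on closed simply connected manifolds in every even dimension at least six, and in no smaller dimension. The main ingredient is Schmitz's loop of nodal slides.

## 1 Introduction

An irrational translation of a torus is symplectic and has no periodic points, because it has non-zero flux. On a closed simply connected symplectic manifold there is no flux, and the identity component of the symplectomorphism group consists of Hamiltonian diffeomorphisms. These have fixed points by the Arnold conjecture [3, 13]. When $c_1=0$ they have infinitely many periodic points, by the Conley conjecture [5, 8]. One is led to ask whether simple connectivity alone is enough:

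> Does every symplectomorphism of a closed simply connected symplectic manifold have a periodic point?

The answer is yes for symplectic mapping classes of finite order, by the above. By Fuller's theorem [4] it is also yes when the Euler characteristic is non-zero, and hence in dimensions two and four. We have found neither a printed statement of the general question nor an answer to it.

In this note we show that the answer is no. The ambient manifold is Schoen's Calabi–Yau threefold [15], and the symplectic form is Kähler. See Theorem 2.1 for the statement and Remark 3.2 for higher dimensions.

The idea comes from Schmitz's counterexample to Lagrangian Poincaré recurrence [14]. He slides a node once around an almost toric base and obtains a symplectomorphism of a simply connected four-manifold which rotates the level sets near the boundary. Flux thus appears on an invariant subset, although the ambient manifold has none. We slide two nodes in opposite directions in a rational elliptic surface, which translates a whole neighbourhood of a fibre by one irrational amount. In a suitable fibre product of two such surfaces, every point has a coordinate in one of the two neighbourhoods, so no point can be periodic. Loops of blow-up points also occur in the ball-swapping maps of [2], and nodal slides were used to build symplectomorphisms in [7].

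The aperiodic symplectic maps previously known to us all live on manifolds that are not simply connected. For example, the minimal symplectomorphisms of Hernández-Corbato and Presas [9] require a locally free symplectic circle action, which forces $b_1>0$. Recent work on periodic points of non-Hamiltonian maps [1] concerns the identity component. In the simply connected case, Usher [16] found Hamiltonian flows whose only closed orbits are constant, and Jiao and Yuan [10] found Hamiltonian diffeomorphisms of irrational Calabi–Yau manifolds with just two fixed points. Closest in technique is [11, Proposition 6.11], where Keating, Smith and Wemyss use irrational fluxes in a $T^4$-fibration to separate Lagrangian spheres.

Our method needs an irrational symplectic class, and the maps it produces are not minimal. Remarks 3.3 and 3.5 describe what remains open.

## 2 The construction

Let $p\colon Y\to\mathbb{P}^1$ be the elliptic surface obtained by blowing up the nine distinct base points of a pencil of plane cubics with smooth general member. Let $F$ be a smooth fibre, and let $E_1,E_2$ be two of the exceptional curves. For a Kähler class $\kappa$ on $Y$ put

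$$\alpha(\kappa)=\frac{\kappa(E_2)-\kappa(E_1)}{\kappa(F)} .$$

Let $p'\colon Y'\to\mathbb{P}^1$ be a second such surface, and assume that $p$ and $p'$ have no common critical value. Schoen's threefold is the fibre product $X=Y\times_{\mathbb{P}^1}Y'$. It is smooth and simply connected, and has trivial canonical bundle (see [15] and Lemma 2.4).

**Theorem 2.1.** *Let $\kappa,\kappa'$ be Kähler classes on $Y,Y'$ such that $\alpha(\kappa)$ and $\alpha(\kappa')$ are irrational. Let $\omega_X$ be any Kähler form on $X$ in the class $\kappa+\kappa'$. Then $(X,\omega_X)$ has a symplectomorphism without periodic points.*

We first state what we need from the loop of slides, and use it to define an aperiodic map $\Phi$ on a submanifold $X_1\subset Y\times Y'$. We then construct the loop. Finally, Lemma 2.4 identifies $X_1$ with $(X,\omega_X)$.

Choose the coordinate $w=re^{i\theta}$ on $\mathbb{P}^1$ so that $0$ is a regular value of $p$ and $p'$, and take $F=p^{-1}(0)$. Write $D_\delta=\{|w|<\delta\}$, $\sigma=r\,dr\wedge d\theta$ and $T^2=\mathbb{R}^2/\mathbb{Z}^2$.

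**Lemma 2.2.** *Let $\kappa$ be a Kähler class on $Y$, and put $\ell=\kappa(F)$ and $\alpha=\alpha(\kappa)$. There are a symplectic form $\omega$ in the class $\kappa$ which tames the complex structure, a symplectomorphism $\varphi$ of $(Y,\omega)$, constants $\delta,m>0$, and an identification $p^{-1}(D_\delta)=T^2\times D_\delta$ under which*

$$p(x,y,w)=w,\qquad \omega=\ell\,dx\wedge dy+m\sigma,\qquad \varphi(x,y,w)=(x+\alpha,y,w).$$

**Constructing $\Phi$.** Apply Lemma 2.2 to both surfaces, with a common $\delta$, and mark the data for $Y'$ with primes. Fix $0<\varepsilon<\delta^2/4$. Let $\eta\colon[0,\infty)\to[0,1]$ be smooth and non-decreasing, with $\eta=0$ on $[0,\delta/2]$ and $\eta=1$ on $[\delta,\infty)$. For $t\in[0,1]$ define a smooth map

$$h_t\colon\mathbb{P}^1\setminus\{0\}\to\mathbb{C},\qquad h_t(w)=\frac{\varepsilon\,\bigl(1-t\eta(|w|)\bigr)}{w}.$$

Let $X_t=X_t^+\cup X_t^-\subset Y\times Y'$, where

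$$
\begin{aligned}
X_t^+&=\{(q,q') : |p(q)|\ge\sqrt\varepsilon,\ \ p'(q')=h_t(p(q))\},\\
X_t^-&=\{(q,q') : |p'(q')|\ge\sqrt\varepsilon,\ \ p(q)=h_t(p'(q'))\}.
\end{aligned}
$$

On $X_t^+$ we have $|p'(q')|\le\sqrt\varepsilon<\delta$. So $q'$ lies in $T^2\times D_\delta$, and its last coordinate is determined by $q$. Hence

$$X_t^+\cong\{|p|\ge\sqrt\varepsilon\}\times T^2, \tag{1}$$

and similarly for $X_t^-$. The two halves meet along $|p|=|p'|=\sqrt\varepsilon$, and near this set $X_t$ is given by $p(q)p'(q')=\varepsilon$. Thus the $X_t$ form a smooth family of closed six-dimensional submanifolds.

They are symplectic. Under (1), the form $\omega\oplus\omega'$ restricts to

$$\bigl(\omega+m'\,p^*h_t^*\sigma\bigr)\oplus\ell'\,dx\wedge dy .$$

The map $h_t$ reverses the angle and its modulus is a non-increasing function of $r$, so $h_t^*\sigma\ge0$. As $p$ is holomorphic, the first summand still tames the complex structure of $Y$. The same argument applies to $X_t^-$.

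Now take $t=1$. The map $\varphi$ preserves the function $p$ on $p^{-1}(D_\delta)$. It also preserves the complement of this set, on which $h_1\circ p=0$. So $\varphi$ preserves the set $\{|p|\ge\sqrt\varepsilon\}$ and the function $h_1\circ p$ on it, and the same holds for $\varphi'$. Therefore $\varphi\times\varphi'$ preserves both halves of $X_1$ and restricts to a symplectomorphism

$$\Phi\colon X_1\to X_1 .$$

On $X_1^+$, the iterate $\Phi^n$ adds $n\alpha'$ to the $x$-coordinate of $q'$. On $X_1^-$, it adds $n\alpha$ to the $x$-coordinate of $q$. If $\alpha$ and $\alpha'$ are irrational, then $\Phi$ has no periodic points.

**Constructing $\varphi$.** We prove Lemma 2.2 in four steps.

*Step 1: the loop.* Blow down $E_1$ and $E_2$ to points $t_1,t_2$ of a surface $N$. The fibre $F$ maps isomorphically onto a curve $T\subset N$ through $t_1$ and $t_2$, and $T\cdot T=2$. Choose an origin on $T$, and identify it with $T^2$ as an oriented Lie group. Put $c_j=\kappa(E_j)$. Then

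$$\kappa=\kappa_N-c_1[E_1]-c_2[E_2]$$

for a class $\kappa_N$ pulled back from $N$, and $\ell=\kappa_N(T)-c_1-c_2$.

Let $B=\{t\in T: t_1+t\ne t_2-t\}$. For $t\in B$, let $Y_t$ be the blow-up of $N$ at $t_1+t$ and $t_2-t$. These surfaces form a smooth projective family $\mathcal{Y}\to B$ with $Y_0=Y$. Let $\mathcal{E}_1,\mathcal{E}_2$ be the exceptional divisors, and let $\mathcal{F}\cong T\times B$ be the proper transform of $T\times B$. The class $\kappa$ extends to

$$\tilde\kappa=\kappa_N-c_1[\mathcal{E}_1]-c_2[\mathcal{E}_2].$$

Since $h^{2,0}(Y)=0$, the class $\kappa$ is a positive combination of finitely many ample classes. The corresponding line bundles extend to $\mathcal{Y}$, and ampleness is a Zariski open condition on $t$ [12, Theorem 1.2.17]. So $\tilde\kappa$ is a Kähler class on $Y_t$ for all but finitely many $t$. Choose a smooth loop $t(s)$, $s\in\mathbb{R}/\mathbb{Z}$, in $B$ which avoids these values, has $t(0)=0$, and is homotopic in $T$ to $s\mapsto(s,0)$.

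Let $Z\to\mathbb{R}/\mathbb{Z}$ be the pull-back of $\mathcal{Y}$ to this loop, with fibres $Z_s$, so that $Z_0=Y$. Let $\Sigma\subset Z$ be the pull-back of $\mathcal{F}$, with fibres $\Sigma_s$. It is a three-torus with coordinates $(x,y,s)$.

The divisors $\mathcal{E}_1$ and $\mathcal{E}_2$ cut $\Sigma$ transversely in the graphs of $t_1+t(s)$ and $t_2-t(s)$. These are Poincaré dual to $(dx-ds)\wedge dy$ and $(dx+ds)\wedge dy$. Hence

$$\tilde\kappa|_\Sigma=\bigl[\ell\,dx\wedge dy+(c_2-c_1)\,dy\wedge ds\bigr]. \tag{2}$$

Since $[\mathcal{F}]=[T\times B]-[\mathcal{E}_1]-[\mathcal{E}_2]$, the normal bundle of $\Sigma$ has Euler class

$$\bigl[2\,dx\wedge dy-(dx-ds)\wedge dy-(dx+ds)\wedge dy\bigr]=0. \tag{3}$$

The cohomology of $\Sigma$ has no torsion, so this bundle is trivial.

*Step 2: a closed form on $Z$.* Let $\Omega_{\rm ref}$ be a closed two-form on $Z$ in the class $\tilde\kappa$. For each $s$ there is a one-form $\mu$ on $Z$ such that $\Omega_{\rm ref}+d\mu$ is Kähler on $Z_s$. This form then tames the complex structure on all nearby fibres. Following Thurston, we patch finitely many such one-forms with a partition of unity in the variable $s$. We arrange that near $s=0$ only the one-form chosen for $Z_0$ is used. Taming is a convex condition, so we obtain a closed form $\Omega$ in the class $\tilde\kappa$ which tames the complex structure on every fibre and is Kähler on $Z_0$.

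By Moser's theorem with the parameter $s$, we may change the coordinates on $\Sigma$ by a fibre-preserving diffeomorphism isotopic to the identity so that $\Omega|_{\Sigma_s}=\ell\,dx\wedge dy$ for all $s$. Since $\Omega$ is closed,

$$\Omega|_\Sigma=\ell\,dx\wedge dy+\bigl(u(s)\,dx+v(s)\,dy\bigr)\wedge ds+d(K\,ds)$$

for smooth functions $u,v$ on $\mathbb{R}/\mathbb{Z}$ and $K$ on $\Sigma$. By (2),

$$\int_0^1u\,ds=0,\qquad\int_0^1v\,ds=c_2-c_1=\ell\alpha. \tag{4}$$

*Step 3: a product form near $\Sigma$.* Let $\nu\to\Sigma$ be the $\Omega$-orthogonal complement of $T\Sigma_s$ in $TZ_s$. It is trivial by (3). Since $\Sigma$ retracts onto $\Sigma_0=F$, the trivialisation $dp$ of $\nu$ over $\Sigma_0$ extends to an oriented trivialisation over $\Sigma$.

Choose a complex-valued function $w$ near $\Sigma$ which vanishes on $\Sigma$, induces this trivialisation, and equals $p$ on $Z_0$. Extend $x$ and $y$ to a neighbourhood of $\Sigma$ so that $dx$ and $dy$ vanish on $\nu$. Then $(x,y,s,w)$ identifies a neighbourhood of $\Sigma$ with the product of $\Sigma$ and a disc. At the points of $\Sigma$,

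$$\Omega|_{TZ_s}=\ell\,dx\wedge dy+f\sigma$$

for a positive function $f$ on $\Sigma$. Regard $f$ and $K$ as functions independent of $w$. Put $m=\min f$ and

$$\Omega_0=\ell\,dx\wedge dy+(u\,dx+v\,dy)\wedge ds+m\sigma,\qquad \lambda_0=\tfrac12(f-m)\,r^2d\theta .$$

The closed form $\Omega-\Omega_0-d(K\,ds)-d\lambda_0$ pulls back to zero on $\Sigma$, and its restriction to each $Z_s$ has size $O(r)$. The radial homotopy formula gives it a primitive $\lambda_1$ whose restriction to each $Z_s$ has size $O(r^2)$.

Let $\beta\colon[0,\infty)\to[0,1]$ be smooth and non-decreasing, with $\beta=0$ on $[0,\frac12]$ and $\beta=1$ on $[1,\infty)$. For small $\rho>0$ put $\chi(r)=\beta(r/\rho)$. Define

$$\widehat\Omega=\Omega_0+d\bigl(\chi\cdot(K\,ds+\lambda_0+\lambda_1)\bigr)$$

on $\{r\le\rho\}$, and $\widehat\Omega=\Omega$ elsewhere. This is a closed form cohomologous to $\Omega$. On $Z_s\cap\{r\le\rho\}$ it equals

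$$\ell\,dx\wedge dy+\Bigl(m+(f-m)\bigl(\chi+\tfrac r2\,\partial_r\chi\bigr)\Bigr)\sigma+O(\rho). \tag{5}$$

The coefficient of $\sigma$ is at least $m$, and it is bounded above independently of $\rho$. So for small $\rho$ the form $\widehat\Omega$ is symplectic on every fibre.

Because $\Omega$ is Kähler on $Z_0$, the splitting $TF\oplus\nu$ along $F$ is complex. It follows from (5) that $\omega=\widehat\Omega|_{Z_0}$ tames the complex structure of $Y$, again for small $\rho$.

*Step 4: the monodromy.* The kernel of $\widehat\Omega$ is spanned by a unique vector field $V$ with $ds(V)=1$. Its flow preserves $\widehat\Omega$, so its time-one map restricts to a symplectomorphism $\varphi$ of $(Y,\omega)$. On $\{r<\rho/2\}$ we have $\widehat\Omega=\Omega_0$, and there

$$V=\partial_s+\frac{v(s)}{\ell}\,\partial_x-\frac{u(s)}{\ell}\,\partial_y .$$

By (4), $\varphi(x,y,w)=(x+\alpha,y,w)$ on this set. For small $\rho$, its intersection with $Z_0$ is all of $p^{-1}(D_{\rho/2})$. This proves Lemma 2.2 with $\delta=\rho/2$. □

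*Remark* 2.3. The following comparison with [14] explains the choice of loop, and is not used in the proof. In [14, Remark 2.1], the sliding node belongs to a non-toric blow-up of weight $c$ on the boundary torus. One circuit of the node carries the blow-up point once around a circle in that torus, and shifts the level at height $h<c$ by $c-h$. This shift depends on $h$, whereas the gluing of $X_1^+$ to $X_1^-$ needs a constant one. Two circuits in opposite directions give $(c_2-h)-(c_1-h)=c_2-c_1$. Equation (3) expresses the cancellation of $h$, and equation (2) records what is left.

It remains to recognise the manifold on which $\Phi$ acts.

**Lemma 2.4.** *The manifold $(X_1,\omega\oplus\omega')$ is symplectomorphic to $(X,\omega_X)$. Moreover, $X$ is simply connected and has trivial canonical bundle.*

*Proof.* The $X_t$ form a smooth family of closed symplectic submanifolds of $Y\times Y'$. Their symplectic classes are constant, so by Moser's theorem $X_1$ is symplectomorphic to $X_0$.

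The submanifold $X_0=\{p=\varepsilon/p'\}$ is complex. Let $\omega_K$ be a product Kähler form on $Y\times Y'$ in the class $\kappa+\kappa'$. On $X_0$ the forms $\omega\oplus\omega'$ and $\omega_K$ are cohomologous and tame the same complex structure. Moser's theorem applies to the segment between them.

Consider the set of $g\in\mathrm{PGL}_2(\mathbb{C})$ for which $p$ and $g\circ p'$ have no common critical value. It is Zariski open, hence connected. It contains the identity by assumption. It also contains $w\mapsto\varepsilon/w$, because the critical values of $p$ have modulus at least $\delta$ and those of $\varepsilon/p'$ have modulus at most $\varepsilon/\delta<\delta$. The fibre products $\{p=g\circ p'\}$ over this set form a smooth family of complex submanifolds. So $(X_0,\omega_K)$ is symplectomorphic to $(X,\omega_K)$. The Kähler forms $\omega_K|_X$ and $\omega_X$ are cohomologous, and a last application of Moser's theorem proves the first claim.

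The divisor $X$ lies in the class of $F\times Y'+Y\times F'$, which is anticanonical. By adjunction its canonical bundle is trivial.

Since $Y$ is simply connected, $\pi_1(Y\setminus F)$ is normally generated by a meridian of $F$. The meridian bounds a disc in the section $E_1$, so this group is trivial. By (1), the fundamental group of each half of $X_1$ is therefore generated by its torus factor. That torus becomes null-homotopic on $\pi_1$ in the other half, where it is a fibre of the elliptic surface. By van Kampen's theorem, $\pi_1(X_1)=1$. □

Together with the construction of $\Phi$, this proves Theorem 2.1.

## 3 Discussion

*Remark* 3.1. For a general Schoen threefold, every Kähler class has the form $\kappa+\kappa'$, with $\kappa$ and $\kappa'$ Kähler and unique up to transferring a multiple of the fibre class [6]. Such a transfer does not change $\alpha(\kappa)$ or $\alpha(\kappa')$. So Theorem 2.1 applies to all Kähler classes outside a countable union of hyperplanes. For these classes, every symplectomorphism in the identity component has infinitely many periodic points [8], while $\Phi$ has none.

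*Remark* 3.2. The map $\Phi\times\mathrm{id}$ on $X\times\mathbb{C}P^{n-3}$ has no periodic points. A closed simply connected manifold of dimension two or four has positive Euler characteristic, so each of its diffeomorphisms has a periodic point [4]. Hence there is a closed simply connected symplectic $2n$-manifold with an aperiodic symplectomorphism if and only if $n\ge3$.

*Remark* 3.3. If $\alpha$ and $\alpha'$ are rational, the construction still works, and every period of $\Phi$ is a multiple of the denominator of $\alpha$ or of $\alpha'$. These denominators can be made arbitrarily large with $\kappa$ and $\kappa'$ integral. So for every $k$ there is an integral Kähler class on $X$ with a symplectomorphism that has no periodic point of period less than $k$. We do not know whether a closed simply connected manifold with integral symplectic class can have a symplectomorphism with no periodic points at all.

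*Remark* 3.4. The map $\Phi$ can be given positive topological entropy. Lemma 2.2 remains true if we compose $\varphi$ with a Hamiltonian diffeomorphism supported in the connected open set $\{|p|>\delta\}$. With one such diffeomorphism we make $\varphi$ the identity on a small ball, and with a second we insert a horseshoe in that ball. The resulting $\Phi$ is still aperiodic, and it contains the product of the horseshoe with a translation of $T^2$.

*Remark* 3.5. No non-trivial iterate of $\Phi$ has a fixed point. So $\Phi$ has infinite order in the symplectic mapping class group, and the fixed point Floer homology of every such iterate vanishes. On the other hand, $\Phi$ preserves both halves of $X_1$, so it is not minimal. We do not know whether a closed simply connected manifold can carry a minimal symplectomorphism, or an aperiodic one that is smoothly isotopic to the identity.
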